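\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title[Fluctuations of monotone triangles and square ice]{Subpolynomial fluctuations of monotone triangles with prescribed bottom row and of square ice with arbitrary boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Monotone triangles and halved monotone triangles with prescribed bottom row are configurations of square ice with fixed boundary values. We show that, in every simply connected region of diameter $N$ and for all boundary values, the height of square ice at any site satisfies a Gaussian concentration inequality with variance parameter $N^{o(1)}$. The classical martingale argument gives the parameter $O(N)$. The proof does not use integrability. It applies to the six vertex model with $\mathsf{c} \ge \max(\mathsf{a},\mathsf{b})$ and, more generally, to integer-valued Lipschitz height functions with translation invariant log-concave weights.
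\end{abstract}

\maketitle

\section{Introduction}

There are two basic questions about alternating sign matrices and their relatives: how many are there, and what does a typical one look like? For monotone triangles and halved monotone triangles with an arbitrary bottom row, the first question is answered by the operator formulas of Fischer~\cite{fischer,fischerhalved}. This article deals with the second. We show that, whatever the bottom row, almost all of these triangles have the same shape, up to an error that is smaller than any power of their size.

A {\it monotone triangle} is an array $(a_{i,j})_{1 \le j \le i \le n}$ of integers such that
$$
a_{i,j} < a_{i,j+1}, \qquad a_{i+1,j} \le a_{i,j}, \qquad a_{i,j} \le a_{i+1,j+1}
$$
whenever the entries involved exist. A {\it halved monotone triangle} is an array $(a_{i,j})_{1 \le i \le n, 1 \le j \le \lceil i/2 \rceil}$ subject to the same inequalities. In the halved case one prescribes, besides the bottom row, an upper bound $K$ for the entries. Alternating sign matrices and vertically symmetric alternating sign matrices arise from bottom rows of consecutive integers, see~\cite{fischerhalved}. The shape of either kind of triangle is recorded by its {\it height function}
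$$
H(i,y) = \# \{ j : a_{i,j} \le y \}, \qquad H(0,y)=0.
$$
Here is a halved monotone triangle with $K=5$, together with the values $H(i,y)$ for $0 \le i \le 4$ and $0 \le y \le 5$.
$$
\begin{array}{cccc}
  &   &   & 4 \\
  &   & 2 &   \\
  & 2 &   & 5 \\
1 &   & 4 &
\end{array}
\qquad \qquad \qquad
\begin{array}{cccccc}
0&0&0&0&0&0\\
0&0&0&0&1&1\\
0&0&1&1&1&1\\
0&0&1&1&1&2\\
0&1&1&1&2&2
\end{array}
$$

\begin{theo}
\label{triangles}
There is an absolute constant $C$ with the following property. Let $N \ge 3$. Choose uniformly at random a monotone triangle, or a halved monotone triangle with upper bound $K \le N$, that has $n \le N$ rows and a prescribed bottom row with entries in $\{1,\ldots,N\}$. Then, for all $i,y$ and all $t \ge 0$,
$$
\Prob\bigl( |H(i,y) - \E H(i,y)| \ge t \bigr) \le 2 \exp\left( - \frac{t^2}{C \, e^{13 \sqrt{\log N \log\log N}}} \right).
$$
\end{theo}

This is a special case of a theorem on random surfaces. Two sites of $\Z^2$ are {\it adjacent}, and form an {\it edge}, if they differ by one of the vectors
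$$
e \in \{(1,0),(0,1),(1,1),(1,-1)\}.
$$
Paths and connected components always refer to this adjacency, and $\partial U$ is the set of sites outside $U$ that are adjacent to a site in $U$. A {\it region} is a finite set $\Lambda \subseteq \Z^2$ whose complement is connected. For each of the four vectors $e$ we fix a {\it weight} $\omega_e : \Z \to [0,\infty)$. We assume that its support is an interval of integers contained in $[-M,M]$, where $M$ is a positive integer, and that it is log-concave, i.e.\ $\omega_e(m)^2 \ge \omega_e(m-1) \omega_e(m+1)$ for all $m$. Given a region $\Lambda$ and {\it boundary values} $b : \Z^2 \setminus \Lambda \to \Z$, the {\it Gibbs measure} in $\Lambda$ assigns to each extension $h:\Z^2 \to \Z$ of $b$ a probability proportional to
$$
\prod_{\{x,x+e\} \cap \Lambda \neq \emptyset} \omega_e\bigl(h(x+e)-h(x)\bigr).
$$
The only assumption on $b$ is that this product is positive for some extension. Our main result is the following.

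\begin{theo}
\label{main}
Let $\Psi(V) = \exp\bigl(9 \sqrt{\log V \log\log V}\bigr)$ for $V \ge 3$. There is a constant $C$, depending only on $M$, such that every Gibbs measure in a region with at most $V$ sites satisfies
$$
\E \, e^{\lambda (h(v) - \E h(v))} \le e^{C \Psi(V) \lambda^2}
$$
for all sites $v$ and all real $\lambda$. Consequently, the variance of $h(v)$ is at most $2C\Psi(V) = V^{o(1)}$, and
$$
\Prob\bigl(|h(v) - \E h(v)| \ge t\bigr) \le 2 e^{-t^2/(4C\Psi(V))} \qquad \text{for all } t \ge 0.
$$
\end{theo}

To obtain the six vertex model with vertex weights $\mathsf{a},\mathsf{b},\mathsf{c}$, let $\omega_{(1,0)}$ and $\omega_{(0,1)}$ be the indicator function of $\{0,1\}$, let $\omega_{(1,1)}$ have the values $\mathsf{a},\mathsf{c},\mathsf{a}$ at $0,1,2$, and let $\omega_{(1,-1)}$ have the values $\mathsf{b},\mathsf{c},\mathsf{b}$ at $-1,0,1$. A unit square then admits six patterns, with weights $\mathsf{ac},\mathsf{ac},\mathsf{bc},\mathsf{bc},\mathsf{c}^2,\mathsf{c}^2$. Thus Theorem~\ref{main} holds, with an absolute constant, for the six vertex model with $\mathsf{c} \ge \max(\mathsf{a},\mathsf{b})$ in any simply connected domain and with any boundary arrows. Square ice is the case $\mathsf{a}=\mathsf{b}=\mathsf{c}$.

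\medskip

The standard estimate for arbitrary boundary values comes from the martingale argument of Cohn, Elkies and Propp~\cite[Theorem~21]{cep}. It gives the inequality of Theorem~\ref{main} with the diameter $N$ of the region in place of $\Psi(V)$, and hence fluctuations of order at most $N^{1/2}$. Aggarwal and Gorin~\cite{ag} improved this to $o(N^{1/2})$ for lozenge tilings of general domains. They used the local statistics of tilings, and they asked whether their approach extends to other models such as the six vertex model. For lozenge tilings of suitable polygons, exact solvability yields much more~\cite{huang1,ah,huang2}.

For the six vertex model with flat boundary values, or in the state of slope zero, the variance is logarithmic in a range of weights~\cite{dhlrr,dkmo}, and there are recent proofs of convergence to the Gaussian free field~\cite{dklm,adhlm,openai}. The boundary values of monotone triangles are far from flat. For such boundary values there is the variational principle of Sheffield~\cite{sheffield} and of Lammers and Tassy~\cite{lt}, which controls deviations of order $N$. For the bottom row $(1,\ldots,n)$, the limit shape~\cite{bo} and the behaviour at its edge~\cite{gorin,liao} have been determined. We know of no bound in the literature that lowers the exponent $1/2$ for square ice with general boundary values, or for monotone triangles with a general bottom row. Theorem~\ref{main} lowers it to $0$.

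One expects that $\Psi(V)$ can be replaced by $\log V$, which would be best possible by~\cite{dhlrr}. We do not prove this. Note that a proof of Theorem~\ref{main} has to use translation invariance, which the martingale argument does not. Indeed, log-concave weights that depend on the position can force $h$ to be constant on concentric squares, with independent steps between them, and then the variance at the center has order $N$.

\medskip

Sections~\ref{exchange} -- \ref{derivation} contain the proof of Theorem~\ref{main}. The idea is as follows. If $h(v)$ fluctuates strongly, then the surface forms a high hill around $v$ with a probability that is not too small. By translation invariance, the difference between a mean surface and a translate of it is a second deformation of this kind, and its level lines can be made to cross those of the hill. We fold both deformations into narrow ridges and average them. The result is a grid of many small hills, each in a small region of its own. Hence the fluctuations are nearly as strong in much smaller regions, and this gives a recursion for the optimal constant.

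In Section~\ref{exchange}, we prove the inequalities for cutting, folding and averaging. In Section~\ref{signs}, we compare small deviations with larger ones. The two deformations are constructed in Section~\ref{translates}, and the recursion is derived and solved in Section~\ref{derivation}. In Section~\ref{applications}, we deduce Theorem~\ref{triangles} and two corollaries.

\section{An exchange inequality and its consequences}
\label{exchange}

The weights $\omega_e$ are fixed from now on. The family of Gibbs measures is preserved by the translations $h \mapsto h_\tau$, where $h_\tau(x) = h(x+\tau)$, and by the reflection that replaces $h(x)$ by $-h(-x)$. If we condition a Gibbs measure in $\Lambda$ on the values outside a region $\Lambda' \subseteq \Lambda$, we obtain a Gibbs measure in $\Lambda'$. To {\it tilt} a Gibbs measure {\it at $v$} means to multiply it by $e^{\lambda h(v)}$ for some $\lambda>0$ and to normalize the result.

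A {\it profile} is a function $p : \Z^2 \to \R$. For $r \ge 1$ we consider the event
$$
[p]_r = \{ h : |h(x)-p(x)| \le r \text{ for all } x \in \Z^2 \}.
$$
Log-concavity will be used in the form
\begin{equation}
\label{logconcave}
\omega_e(m_1) \, \omega_e(m_2) \le \omega_e(m_1') \, \omega_e(m_2'),
\end{equation}
which holds if $m_1'$ and $m_2'$ lie between $m_1$ and $m_2$ and $m_1'+m_2'=m_1+m_2$. We also need the four functions theorem of Ahlswede and Daykin~\cite{ad}. It states that if $U$ is finite and $F_1,\ldots,F_4 : \Z^U \to [0,\infty)$ are finitely supported functions with
$$
F_1(k) F_2(l) \le F_3(\min(k,l)) \, F_4(\max(k,l)) \qquad \text{for all } k,l \in \Z^U,
$$
then $(\sum F_1)(\sum F_2) \le (\sum F_3)(\sum F_4)$.

\begin{lem}
\label{swap}
Let $\mu_1,\mu_2$ be Gibbs measures in $\Lambda_1,\Lambda_2$, each of them possibly tilted at a site. Let $U \subseteq \Lambda_1 \cap \Lambda_2$, and assume that $\mu_1$ is not tilted at a site of $U$. Let $p_1,p_2$ be profiles and $m \in \Z$. Suppose that $h_1 \le h_2+m$ on $\partial U$ for all $h_1 \in [p_1]_r$ and $h_2 \in [p_2]_r$ with $\mu_1(h_1) \mu_2(h_2) > 0$. Define
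$$
q_1 = \min(p_1,p_2+m), \qquad q_2 = \max(p_1-m,p_2) \qquad \text{on } U,
$$
and $q_1=p_1$, $q_2=p_2$ outside $U$. Then
$$
\mu_1[p_1]_r \; \mu_2[p_2]_r \le \mu_1[q_1]_r \; \mu_2[q_2]_r.
$$
\end{lem}

The hypothesis on $\partial U$ holds in particular if $p_1 - p_2 \le m-2r$ on $\partial U$.

\medskip

{\it Proof.} Take $h_1,h_2$ as in the hypothesis and replace them on $U$ by $\min(h_1,h_2+m)$ and $\max(h_1-m,h_2)$. The new pair lies in $[q_1]_r \times [q_2]_r$. By the hypothesis, it is given by the same formulas on $\partial U$, and thus at both ends of every edge that meets $U$. Such an edge contributes to the weights of both measures. The two new increments along it lie between the two old ones and have the same sum, so \eqref{logconcave} applies. The other edges and the tilt of $\mu_1$ are not affected, and the factor coming from the tilt of $\mu_2$ can only increase. Therefore the product of the two probabilities does not decrease.

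Now fix the values of $h_1$ and $h_2$ outside $U$, apply the four functions theorem to the restrictions of $h_1$ and $h_2+m$ to $U$, and sum over the fixed values. \qed

\medskip

The first part of the next lemma is the well-known monotonicity in the boundary values. The second part is an approximate maximum principle.

\begin{lem}
\label{maximum}
(1) If two Gibbs measures in the same region $\Lambda$ have boundary values with $b_1 \le b_2+m$ on $\partial \Lambda$, where $m \in \Z$, then their samples satisfy $\E h_1(x) \le \E h_2(x)+m$ for all $x \in \Lambda$.

(2) Let $\mu_1,\mu_2$ and $U$ be as in the first two sentences of Lemma~\ref{swap}, and let $\mu_1[p_1]_r \ge 3/4$ and $\mu_2[p_2]_r \ge 3/4$. Then
$$
p_1(x)-p_2(x) \le \max_{\partial U} (p_1-p_2) + 5r \qquad \text{for all } x \in U.
$$
\end{lem}

{\it Proof.} (1) Let $\pi_1,\pi_2$ be the distributions of $h_1$ and $h_2+m$ on $\Z^\Lambda$, and let $\chi$ be the indicator function of $\{k : k(x) \ge j\}$. By \eqref{logconcave}, the four functions theorem applies to $\chi\pi_1,\pi_2,\pi_1,\chi\pi_2$. It gives $\Prob(h_1(x) \ge j) \le \Prob(h_2(x)+m \ge j)$ for all $j$.

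(2) Apply Lemma~\ref{swap} with $m = \lceil \max_{\partial U}(p_1-p_2) + 2r \rceil$. We obtain $\mu_1[q_1]_r \ge 9/16$, so that $[q_1]_r$ and $[p_1]_r$ intersect. Hence $p_1 \le q_1+2r \le p_2+m+2r$ on $U$. \qed

\medskip

For a positive integer $\ell$ and $z \in \R$, let $\delta_\ell(z)$ denote the distance from $z$ to $2\ell\Z$. The following lemma allows us to fold and to average profiles. It belongs to the family of discrete Pr\'ekopa--Leindler inequalities of Klartag and Lehec~\cite{kl} and of Halikias, Klartag and Slomka~\cite{hks}. We derive it directly from Lemma~\ref{swap}.

\begin{lem}
\label{fold}
Let $\mu$ be a Gibbs measure in $\Lambda$, and let $p_1,p_2$ be profiles that agree with its boundary values outside $\Lambda$. Set
$p_{\pm} = \frac12 (p_1+p_2) \pm \frac12 \delta_\ell(p_1-p_2)$. Then
$$
\mu[p_1]_r \, \mu[p_2]_r \le \mu[p_+]_r \, \mu[p_-]_r
\qquad \text{and} \qquad
\mu[p_1]_r \, \mu[p_2]_r \le \Bigl( \mu\bigl[\tfrac12 (p_1+p_2)\bigr]_{r+1} \Bigr)^2.
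$$
\end{lem}

{\it Proof.} Lemma~\ref{swap} applies with $\mu_1=\mu_2=\mu$, $U=\Lambda$ and any $m \ge 0$. It preserves the sum of the two profiles. With $m=\ell$, it changes their difference $z$ into $\min(z,2\ell-z)$. With $m=0$ and the roles of the profiles interchanged, it changes $z$ into $|z|$. Both maps preserve $\delta_\ell(z)$. If we apply them alternately, then, after finitely many steps, the difference lies in $[0,\ell]$ at all sites, and so it equals $\delta_\ell(p_1-p_2)$. This proves the first inequality. The second follows by taking $\ell=1$. \qed

\section{A representation by independent signs}
\label{signs}

In this section we write the difference of two independent samples as a sum of bounded terms with independent signs. For tilings this is the familiar fact that the loops of the double dimer model are oriented independently. The construction below is a variant of Sheffield's cluster swapping~\cite{sheffield} and of the spin representation of the six vertex model, see for instance~\cite{lis}. We set $\theta = 1/(4M)$.

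\begin{lem}
\label{mixture}
Let $h,h'$ be independent samples from a Gibbs measure, possibly tilted at a site, and let $D=h-h'$. Then, for every site $x_0$ and all real $\eta$ with $|\eta| \le \theta/2$,
$$
\log \E \, e^{\eta (h(x_0)-\E h(x_0))} \le \frac{2\eta^2}{\theta^2} \, \log \E \, e^{\theta D(x_0)}.
$$
\end{lem}

{\it Proof.} We condition on $S=h+h'$. Then the tilt contributes a constant, and $D$ vanishes outside the region $\Lambda$ and has the parity of $S$. An edge that meets $\Lambda$ contributes the factor
$$
\omega_e\left(\frac{\nabla S + \nabla D}{2}\right) \omega_e\left(\frac{\nabla S - \nabla D}{2}\right),
$$
where $\nabla$ denotes the increment along the edge. By \eqref{logconcave}, this is a non-increasing function of $|\nabla D|$, and it vanishes for $|\nabla D|>2M$. Thus it is a non-negative combination of the indicator functions of $|\nabla D| \le t$ with $0 \le t \le 2M$. The distribution of $D$ is therefore a mixture of uniform distributions, and we condition on the component of this mixture. Now $D$ is uniform among the {\it admissible} functions: those that vanish outside $\Lambda$, have the parity of $S$ and satisfy $|D(y)-D(x)| \le t_{xy}$ on all edges $xy$. Here $t_{xy} \le 2M$, and we put $t_{xy}=0$ if the edge does not meet $\Lambda$.

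Let $\ell=4M$. We condition further on $F=\delta_\ell(D)$, and note that $|F(y)-F(x)| \le t_{xy}$. Call a site {\it free} if $0<F(x)<\ell$. We have $D \equiv \sigma F \pmod{2\ell}$ with signs $\sigma(x)=\pm 1$ that are uniquely determined at the free sites. At the other sites we set $\sigma(x)=1$. Call an edge {\it loose} if
$$
|F(x)+F(y)-2k_{xy}| \le t_{xy}
$$
for some $k_{xy} \in \{0,\ell\}$, which is then unique. Otherwise call it {\it rigid} and put $k_{xy}=0$. An edge with $\sigma(x) \neq \sigma(y)$ must be loose. On every edge we have
\begin{equation}
\label{increment}
D(y)-D(x) = \sigma(y) \bigl(F(y)-k_{xy}\bigr) - \sigma(x) \bigl(F(x)-k_{xy}\bigr),
\end{equation}
because both sides are congruent modulo $2\ell$ and have absolute value at most $t_{xy}$. If $x$ is not free, then all edges at $x$ are loose with $k_{xy}=F(x)$, so $x$ does not contribute to \eqref{increment}.

The rigid edges partition the free sites into connected {\it clusters}, and $\sigma$ is constant on each cluster. Conversely, choose a sign for each cluster arbitrarily. The right-hand side of \eqref{increment} then has absolute value at most $t_{xy}$ and is congruent to $\sigma(y)F(y)-\sigma(x)F(x)$ modulo $2\ell$. Its sum around three mutually adjacent sites is a multiple of $2\ell=8M$ of absolute value at most $6M$, hence zero. Such triangles generate all cycles, so \eqref{increment} defines a function $D$ up to an additive constant. This function is constant on the connected set $\Z^2 \setminus \Lambda$, and we normalize it to vanish there. Then $D \equiv \sigma F \pmod{2\ell}$, and $D$ is admissible. We conclude that the signs $\sigma_X$ of the clusters $X$ are conditionally independent and uniform.

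By \eqref{increment}, $D=\sum_X \sigma_X m_X$, where $2m_X$ is the change of $D$ caused by switching $\sigma_X$ from $-1$ to $1$. The same formula shows that $m_X-F$ equals a constant $\gamma$ on $X$, that $m_X \in \{\gamma,\gamma+\ell\}$ on $\partial X$, and that $m_X$ is constant on each component of the complement of $X$. Thus $\gamma \le m_X \le \gamma+\ell$ everywhere. Since $m_X$ vanishes outside $\Lambda$, we have $|m_X| \le \ell = 1/\theta$.

Let $T=\sum_X m_X(x_0)^2$, and now remove all the conditioning. We have shown that $\E \, e^{\eta D(x_0)} = \E \prod_X \cosh(\eta \, m_X(x_0))$ for all real $\eta$. We use $\cosh z \le e^{z^2/2}$, then Jensen's inequality, and finally $e^{z^2/4} \le \cosh z$ for $|z| \le 1$. For $|\eta| \le \theta/2$ this gives
$$
\E \, e^{\eta D(x_0)} \le \E \, e^{\eta^2 T/2} \le \bigl( \E \, e^{\theta^2 T/4} \bigr)^{2\eta^2/\theta^2} \le \bigl( \E \, e^{\theta D(x_0)} \bigr)^{2\eta^2/\theta^2}.
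$$
By Jensen's inequality with respect to $h'$, the left-hand side is at least $\E \, e^{\eta(h(x_0)-\E h(x_0))}$. \qed

\section{Two deformations with crossing level lines}
\label{translates}

For real $W \ge 0$, let $\kappa(W)$ be the least number such that
$$
\log \E \, e^{\lambda(h(v)-\E h(v))} \le \kappa(W) \lambda^2
$$
for all Gibbs measures in regions with at most $W$ sites, all $v$ and all real $\lambda$. The function $\kappa$ is non-decreasing and vanishes for $W<1$. The values of $h(v)$ lie in an interval of length $2MW$, so Hoeffding's lemma gives $\kappa(W) \le M^2W^2$. Theorem~\ref{main} will follow from the recursion below.

\begin{prop}
\label{recursion}
Let $V$ be sufficiently large in terms of $M$, and let $L=\log V$. If $W \le V$ and $\kappa(W) \ge L^{10}$, then
$$
\kappa(W) \le L^7 \, \kappa\left( \frac{L^9 \, W}{\kappa(W)} \right).
$$
\end{prop}

The proof occupies this section and the next. Throughout, $V$ and $W$ are as in the proposition and $\kappa=\kappa(W)$. The letters $c$ and $C$ denote positive constants that depend only on $M$ and may change from line to line.

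We first select a measure that is nearly extremal. There are a Gibbs measure $\mu$ in a region $\Lambda$ with $|\Lambda| \le W$, a site $v$ and a number $\eta \neq 0$ such that the function
$$
\Phi(\lambda)=\log \E_\mu \, e^{\lambda(h(v)-\E_\mu h(v))}
$$
satisfies $\Phi(\eta) \ge \kappa\eta^2/2$. If $|\eta| \le \theta/2$, then Lemma~\ref{mixture} gives $\Phi(\theta)+\Phi(-\theta) \ge \kappa\theta^2/4$. In either case, after reflecting the measure if necessary, there is a $\lambda$ with
$$
\lambda \ge \theta/2 \qquad \text{and} \qquad \Phi(\lambda) \ge \kappa\lambda^2/8.
$$
Let $\nu$ be the tilt of $\mu$ at $v$ with this parameter $\lambda$, and define
$$
f=\E_\mu h, \qquad g=\E_\nu h, \qquad u=g-f, \qquad A=u(v).
$$
The function $u$ is the hill mentioned in the introduction. It vanishes outside $\Lambda$ and changes by at most $2M$ along an edge. Since $\Phi$ is convex,
\begin{equation}
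\label{amplitude}
A=\Phi'(\lambda) \ge \frac{\Phi(\lambda)}{\lambda} \ge \frac{\kappa\lambda}{8} \ge \frac{\theta\kappa}{16} \ge cL^{10}.
\end{equation}
We set
$$
r=\lceil 2L\sqrt{A} \, \rceil, \qquad B=A/L^3, \qquad \varepsilon=e^{-17A^2/\kappa}.
$$
By \eqref{amplitude}, the ratios $M/r$ and $r/B$ are at most $C/L$. We will use without further comment that they are as small as we please.

\begin{lem}
\label{precision}
We have $\mu[f]_r \ge 3/4$ and $\nu[g]_r \ge 3/4$. Moreover, $\mu[f]_r \ge \varepsilon$ and $\mu[g]_r \ge \varepsilon$.
\end{lem}

{\it Proof.} Since $\Phi \ge 0$, the Cauchy--Schwarz inequality gives, for every site $x$,
$$
\E_\nu \, e^{\pm 2\lambda(h(x)-f(x))} \le \E_\mu \, e^{\lambda(h(v)-f(v)) \pm 2\lambda(h(x)-f(x))} \le e^{10\kappa\lambda^2}.
$$
So the difference $D$ of two independent samples from $\nu$ satisfies $\log \E \, e^{2\lambda D(x)} \le 20\kappa\lambda^2$. As $\theta \le 2\lambda$, Jensen's inequality and \eqref{amplitude} yield $\log \E \, e^{\theta D(x)} \le 10\theta\kappa\lambda \le CA$. By Lemma~\ref{mixture},
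$$
\E_\nu \, e^{\pm (h(x)-g(x))/\sqrt{A}} \le C.
$$
The same bound holds for $\mu$ and $f$, because $\kappa \le CA$. In both cases a deviation larger than $r$ at $x$ has probability at most $CV^{-2}$, and the first assertion follows by summing over $x \in \Lambda$.

On $[g]_r$, the density of $\mu$ with respect to $\nu$ is at least $e^{-\lambda(A+r)} \ge e^{-2\lambda A} \ge e^{-16A^2/\kappa}$. This implies the second assertion, since $A^2/\kappa \ge 1$. \qed

\medskip

A {\it circuit} is a simple closed path that consists of horizontal and vertical steps only. A site that is not on a circuit lies {\it inside} or {\it outside} it, and we say that the circuit {\it surrounds} the sites inside. We need two standard facts about the square lattice, see~\cite[Chapter~2]{kesten}.
\begin{itemize}
\item A path from the inside of a circuit to its outside meets the circuit. In particular, a region that contains a circuit also contains its inside.
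\item If $Y$ is finite and $x$ lies in a finite component of $\Z^2 \setminus Y$, then $Y$ contains a circuit that surrounds $x$.
\end{itemize}
The next lemma says that, up to small errors, $u$ has no peak other than $v$ and no pits.

\begin{lem}
\label{hill}
(1) If $s \ge 0$ and $u(x)>s+5r$, then $x$ is joined to $v$ by a path on which $u>s$.

(2) Let $\Gamma$ be a circuit that avoids $v$ and on which $0<s_1 \le u \le s_2$. Then $u \ge s_1-5r$ inside $\Gamma$, and $u \le s_2+5r$ on the side of $\Gamma$ that does not contain $v$.
\end{lem}

{\it Proof.} All assertions follow from Lemma~\ref{maximum}~(2) and Lemma~\ref{precision}. For (1), let $U$ be the component of $\{u>s\}$ that contains $x$. If $v \notin U$, we could take $(p_1,p_2)=(g,f)$ and would obtain $u(x) \le s+5r$. In (2), the circuit and hence its inside lie in $\Lambda$. For the lower bound, let $U$ be the inside and $(p_1,p_2)=(f,g)$. For the upper bound, let $U$ be the set of sites of $\Lambda$ on the side without $v$, and let $(p_1,p_2)=(g,f)$. Every site of $\partial U$ lies on $\Gamma$ or outside $\Lambda$, so $u \le s_2$ on $\partial U$. \qed

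\medskip

Next we find a range of levels in which translations change $u$ only moderately. Let $\|\cdot\|$ be the maximum norm. For integers $j$ with $0 \le j \le L^3-1$, define
$$
d_j=\min\{ \|x-y\| : u(x) \le jB, \ u(y) \ge (j+1)B \}.
$$
Then $B/(2M) \le d_j \le V$. Let $J=\lceil 100L \rceil$. Start at the index $\lfloor L^3/2 \rfloor$ and, as long as possible, move by at most $J$ to an index at which $d_j$ is less than half of its current value. There are at most $2L$ moves. So we end at an index $i$ with $L^3/4 \le i \le 3L^3/4$ and
$$
d_j \ge d_i/2 \qquad \text{for } |j-i| \le J.
$$
We claim that if $\|\tau\| \le d_i$ and $|s-iB| \le (J-5)B$, then
\begin{equation}
\label{shift}
u(x) \ge s \ \Rightarrow \ u(x+\tau) \ge s-4B, \qquad
u(x) \le s \ \Rightarrow \ u(x+\tau) \le s+4B.
\end{equation}
Indeed, $\tau$ is a sum of three integer vectors of norm at most $\lceil d_i/3 \rceil<d_i/2$. A step of this length cannot lead from $\{u \ge (j+1)B\}$ to $\{u \le jB\}$, or back, if $|j-i| \le J$.

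The {\it oscillation} of a function on a finite set is the difference between its maximum and its minimum there. The following lemma produces the second deformation.

\begin{lem}
\label{crossing}
There are a profile $p \in \{f,g\}$, a vector $\tau \in \Z^2$ with $\|\tau\| \le d_i$ and a number $s$ with $|s-iB| \le (J-20)B$ such that $w=p_\tau-p$ has the following properties.
\begin{itemize}
\item[(a)] The oscillation of $w$ on $Z=\{|u-s| \le 12B\}$ is at most $9B$.
\item[(b)] The oscillation of $w$ is at least $B/20$ on every circuit $\Gamma \subseteq \{|u-s| \le B/20\}$ that surrounds $v$.
\end{itemize}
\end{lem}

{\it Proof.} Let $\rho(\tau,t)$ be the oscillation of $f_\tau-f$ on $\{u \ge t\}$. Choose $x_0$ and $\tau_0$ with
$$
u(x_0) \le iB, \qquad u(x_0+\tau_0) \ge (i+1)B, \qquad \|\tau_0\|=d_i.
$$

{\it Case 1: $\rho(\tau_0,(i-12)B) \le B/10$.} We take $p=g$, $\tau=\tau_0$ and $s=(i+\frac12)B$, so that
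$$
w=(f_\tau-f)+(u_\tau-u).
$$
On $Z$, the first summand has oscillation at most $B/10$, and the second has absolute value at most $4B$ by \eqref{shift}. This proves (a).

Let $\Gamma$ be as in (b). We have $u(x_0) \le s-B/2$. As $u(v) \ge s+5B$, \eqref{shift} gives $u(v-\tau) \ge s+B$. By Lemma~\ref{hill}~(2), $x_0$ lies outside $\Gamma$ and $v-\tau$ lies inside. By Lemma~\ref{hill}~(1), there is a path from $x_0+\tau$ to $v$ on which $u>s+B/2-6r$. Its translate by $-\tau$ meets $\Gamma$ at a site $x$, and there
$$
u(x+\tau)-u(x) \ge 9B/20-6r.
$$
On the other hand, let $x'$ be a site of $\Gamma$ whose scalar product with $\tau$ is maximal. Then $x'+\tau$ lies outside $\Gamma$, and Lemma~\ref{hill}~(2) gives
$$
u(x'+\tau)-u(x') \le B/10+5r.
$$
Therefore $w(x)-w(x') \ge B/4-11r \ge B/20$.

{\it Case 2: $\rho(\tau_0,(i-12)B)>B/10$.} We look for a pair $(\tau,t)$ with
\begin{equation}
\label{doubling}
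\rho(\tau,t)>B/10 \qquad \text{and} \qquad \rho(\tau,t-13B) \le 9B,
\end{equation}
starting from $(\tau_0,(i-12)B)$. Suppose that the current pair satisfies the first inequality but not the second. Write $\tau=\tau_1+\tau_2$ with $\|\tau_1\|,\|\tau_2\| \le \lceil \|\tau\|/2 \rceil$. The identity
$$
(f_\tau-f)(x)=(f_{\tau_1}-f)(x)+(f_{\tau_2}-f)(x+\tau_1)
$$
and \eqref{shift} show that $\rho(\tau_k,t-17B)>4B$ for $k=1$ or $k=2$. We continue with this pair $(\tau_k,t-17B)$. After at most $2L$ steps we would have $\|\tau\| \le 1$, and then $\rho(\tau,t) \le 2M<B/10$. Hence we reach a pair satisfying \eqref{doubling} before that. All levels used on the way are within $(J-20)B$ of $iB$, so the use of \eqref{shift} is justified.

We take $p=f$, the final vector $\tau$, and $s=t-B$. Then (a) follows from the second inequality in \eqref{doubling}. Let $\Gamma$ be as in (b), and let $U$ be its inside. By Lemma~\ref{hill}~(2), we have $\{u \ge t\} \subseteq U \subseteq \{u \ge s-B\}$. So $w$ has oscillation more than $B/10$ on $U$, and $U \subseteq \Lambda \cap (\Lambda-\tau)$ by \eqref{shift}. We apply Lemma~\ref{maximum}~(2), in both orders, to $\mu$ and its translate, which is a Gibbs measure in $\Lambda-\tau$. It follows that the oscillation of $w$ on $\partial U \subseteq \Gamma$ is at least $B/10-10r \ge B/20$. \qed

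\medskip

We fix $p,\tau,s,w$ and $Z$ as in the lemma, and put $Z_0=\{|u-s| \le B\}$. It follows from \eqref{shift} that
\begin{equation}
\label{inside}
\{u \ge s-12B\} \subseteq \Lambda \cap (\Lambda-\tau) \qquad \text{and} \qquad v, \, v-\tau \notin Z.
\end{equation}
In particular, $w$ changes by at most $2M$ along an edge in $Z$. The translate $p_\tau$ does not have the boundary values of $\mu$, but the exchange inequality allows us to repair this.

\begin{lem}
\label{cutoff}
There is a profile $p'$ that agrees with $f$ outside $\Lambda$, satisfies $\mu[p']_r \ge \varepsilon^2$, and for which $p'-p-w$ is constant on $Z_0$.
\end{lem}

{\it Proof.} Let $\mu_\tau$ be the distribution of $h_\tau$ under $\mu$, so that $\mu_\tau[p_\tau]_r \ge \varepsilon$. Let $U=\{u>s-11B\}$. Then $Z_0 \subseteq U \subseteq \Lambda \cap (\Lambda-\tau)$ and $\partial U \subseteq Z$. Choose $w_0$ with $w_0 \le w \le w_0+9B$ on $Z$.

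If $p=f$, let $m=\lceil s-11B-w_0+2r \rceil$. The function $g-f_\tau=u-w$ is at most $m-2r$ on $\partial U$, and it is at least $s-10B-w_0 \ge m$ on $Z_0$. We apply Lemma~\ref{swap} to $(\mu_1,p_1)=(\mu,g)$ and $(\mu_2,p_2)=(\mu_\tau,f_\tau)$, and let $p'=q_1$. Then $p'=f_\tau+m$ on $Z_0$.

If $p=g$, let $m=\lceil s-2B+w_0+2r \rceil$. The function $g_\tau-f=u+w$ is at most $m-2r$ on $\partial U$, and it is at least $s-B+w_0 \ge m$ on $Z_0$. We apply Lemma~\ref{swap} to $(\mu_1,p_1)=(\mu_\tau,g_\tau)$ and $(\mu_2,p_2)=(\mu,f)$, and let $p'=q_2$. Then $p'=g_\tau-m$ on $Z_0$.

In both cases Lemma~\ref{swap} and Lemma~\ref{precision} give $\mu[p']_r \ge \varepsilon^2$. \qed

\section{Derivation of the concentration inequality}
\label{derivation}

We keep the notation of the previous section and set
$$
z=p'-p, \qquad \ell=30r.
$$
On $Z_0$, the functions $z$ and $w$ differ by a constant. We use $u$ and $z$ as coordinates there. A pair $(\alpha,\beta) \in (2\ell\Z)^2$ is called a {\it node} if $|\alpha-s| \le B/40$ and there is a site $x_{\alpha,\beta}$ with
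$$
|u(x_{\alpha,\beta})-\alpha| \le M \qquad \text{and} \qquad |z(x_{\alpha,\beta})-\beta| \le M.
$$
For each node, consider the finite set
$$
Y_{\alpha,\beta}=\{ x : |u(x)-\alpha|+|z(x)-\beta| \le 16r \}.
$$
The {\it cell} $\Omega_{\alpha,\beta}$ is the union of $Y_{\alpha,\beta}$ and all finite components of its complement. It is a region, it contains $x_{\alpha,\beta}$, and $\partial\Omega_{\alpha,\beta} \subseteq \partial Y_{\alpha,\beta}$.

\begin{lem}
\label{cells}
There are at least $cB^2/r^2$ nodes. The cells are contained in $Z_0$, and no edge meets the cells of two different nodes.
\end{lem}

{\it Proof.} There are at least $cB/r$ numbers $\alpha \in 2\ell\Z$ with $|\alpha-s| \le B/40$. For each of them, the set $\{|u-\alpha| \le M\}$ avoids $v$ and meets every path from $v$ to the complement of $\Lambda$. So it contains a circuit that surrounds $v$. By Lemma~\ref{crossing}~(b), $z$ has oscillation at least $B/20$ on this circuit, and it changes by at most $2M$ in each step. Hence $z$ comes within $M$ of at least $cB/r$ numbers $\beta \in 2\ell\Z$. This proves the first assertion.

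Different nodes differ by at least $60r$ in one coordinate. For the other assertions it is therefore enough to show that
\begin{equation}
\label{cellbound}
|u-\alpha| \le 21r \quad \text{and} \quad |z-\beta| \le 21r \qquad \text{on } \Omega_{\alpha,\beta}.
\end{equation}
This is clear on $Y_{\alpha,\beta}$. Any other site of the cell lies in the inside $U$ of a circuit $\Gamma \subseteq Y_{\alpha,\beta}$. On $\Gamma$ we have $|u-s| \le B/20$, and the oscillation of $w$ is at most $32r<B/20$. By Lemma~\ref{crossing}~(b), $v$ lies outside $\Gamma$. Now Lemma~\ref{hill}~(2) gives $|u-\alpha| \le 21r$ on $U$, and thus $U \subseteq Z_0$. By \eqref{inside}, $U$ is contained in $\Lambda \cap (\Lambda-\tau)$ and contains neither $v$ nor $v-\tau$. So Lemma~\ref{maximum}~(2) applies to $p$ and $p_\tau$ in both orders. Here we use $\mu$ and its translate if $p=f$, and $\nu$ and its translate if $p=g$. We obtain $|z-\beta| \le 21r$ on $U$, which proves \eqref{cellbound}. \qed

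\medskip

{\it Proof of Proposition~\ref{recursion}.} Let $h,h'$ be independent samples from $\mu$, and let $D=h-h'$. We estimate in two ways the probability of the event $\mathcal{G}$ that
\begin{equation}
\label{peak}
D(x_{\alpha,\beta}) \ge r+\max_{\partial\Omega_{\alpha,\beta}} D
\end{equation}
holds for all nodes.

For the lower bound, apply the first inequality of Lemma~\ref{fold} to the pairs $(g,f)$ and $(p',p)$. Then apply the second inequality to the two resulting profiles with a plus sign, and to the two with a minus sign. For
$$
P_{\pm}=\frac{f+g+p+p'}{4} \pm \frac{\delta_\ell(u)+\delta_\ell(z)}{4}
$$
we obtain, by Lemma~\ref{precision} and Lemma~\ref{cutoff},
$$
\bigl( \mu[P_+]_{r+1} \, \mu[P_-]_{r+1} \bigr)^2 \ge \mu[f]_r \, \mu[g]_r \, \mu[p]_r \, \mu[p']_r \ge \varepsilon^5.
$$
If $h \in [P_-]_{r+1}$ and $h' \in [P_+]_{r+1}$, then $D$ is everywhere within $3r$ of $-\frac12(\delta_\ell(u)+\delta_\ell(z))$. Thus $D(x_{\alpha,\beta}) \ge -M-3r \ge -4r$. On $\partial Y_{\alpha,\beta}$ we have
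$$
16r<|u-\alpha|+|z-\beta| \le 16r+4M \le \ell,
$$
so that $\delta_\ell(u)+\delta_\ell(z)>16r$ and $D<-5r$ there. This implies \eqref{peak}, and therefore
\begin{equation}
\label{lower}
\Prob(\mathcal{G}) \ge \varepsilon^3=e^{-51A^2/\kappa}.
\end{equation}

For the upper bound, let $n$ be the number of nodes. By Lemma~\ref{cells} and \eqref{amplitude},
$$
n \ge cB^2/r^2 \ge cA/L^8 \ge c\kappa/L^8.
$$
The cells are disjoint subsets of $\Lambda$, so at least half of them have at most $2W/n \le L^9W/\kappa$ sites. Call these cells {\it small}, and put $\kappa'=\kappa(L^9W/\kappa)$. We condition on the values of $h$ and $h'$ outside the small cells. By Lemma~\ref{cells}, the restrictions of $h$ and $h'$ to the small cells are then all independent, and each of them is distributed according to a Gibbs measure in its cell. By Lemma~\ref{maximum}~(1), the conditional mean of $D(x_{\alpha,\beta})$ is at most the maximum in \eqref{peak}. By the definition of $\kappa'$, the conditional probability of \eqref{peak} for a small cell is thus at most $e^{2\kappa'\eta^2-\eta r}$ for every $\eta>0$. Since $\Prob(\mathcal{G})>0$, we must have $\kappa'>0$, and the choice $\eta=r/(4\kappa')$ gives
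\begin{equation}
\label{upper}
\Prob(\mathcal{G}) \le e^{-nr^2/(16\kappa')} \le e^{-cB^2/\kappa'}.
\end{equation}
As $B=A/L^3$, the comparison of \eqref{lower} and \eqref{upper} yields $\kappa \le CL^6\kappa' \le L^7\kappa'$. \qed

\bigskip

It remains to solve the recursion.

\medskip

{\it Proof of Theorem~\ref{main}.} We have to show that $\kappa(V) \le C\Psi(V)$. Since $\kappa(V) \le M^2V^2$, we may assume that $V$ is large in terms of $M$. Let
$$
L=\log V, \qquad R=e^{\sqrt{L\log L}}, \qquad W_j=VR^{-j}.
$$
Let $k \ge 0$ be minimal with $\kappa(W_k)<RL^9$. As $\kappa$ vanishes on $[0,1)$, we have $k \le \sqrt{L/\log L}+1$. For $j<k$ we have $\kappa(W_j) \ge RL^9 \ge L^{10}$, and Proposition~\ref{recursion} gives $\kappa(W_j) \le L^7\kappa(W_{j+1})$. Consequently,
$$
\kappa(V) \le L^{7k} \, RL^9 \le R^8L^{16} \le R^9=\Psi(V).
$$
The bound on the variance follows by letting $\lambda \to 0$, and the tail bound follows from Markov's inequality. \qed

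\section{From height functions to monotone triangles}
\label{applications}

We now return to the triangles of the introduction.

\medskip

{\it Proof of Theorem~\ref{triangles}.} For ordinary monotone triangles put $K=N$. The rows of a triangle are determined by $H$. Their strict increase means that $H(i,y)-H(i,y-1) \in \{0,1\}$. The inequalities $a_{i+1,j} \le a_{i,j}$ say that $H(i+1,y) \ge H(i,y)$ for all $y$, and the inequalities $a_{i,j} \le a_{i+1,j+1}$ say that $H(i+1,y) \le H(i,y)+1$ for all $y$.

On the boundary of the rectangle $\{0,\ldots,n\} \times \{0,\ldots,K\}$ the values of $H$ are prescribed. Indeed, $H(0,y)=H(i,0)=0$, the bottom row determines $H(n,y)$, and $H(i,K)$ equals $i$ in the ordinary case and $\lceil i/2 \rceil$ in the halved case. Conversely, every function on the rectangle with these boundary values and with horizontal and vertical increments in $\{0,1\}$ comes from a unique triangle. Hence $H$ is distributed according to the Gibbs measure of square ice in the interior of the rectangle, which is a region with at most $N^2$ sites. The assertion follows from Theorem~\ref{main} with $V=N^2$, because $9\sqrt{2}<13$. \qed

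\medskip

Theorem~\ref{triangles} remains true, with the same constant, if a triangle has weight $Q^m$, where $Q \ge 1$ and $m$ is the number of entries above the bottom row that do not occur in the next row. For alternating sign matrices, $m$ is the number of $-1$s. The number of unit squares of type $\mathsf{c}$ is $2m$ plus a constant, so this is the case $\mathsf{a}=\mathsf{b}=1$, $\mathsf{c}=\sqrt{Q}$ of Theorem~\ref{main}.

In terms of the entries, the theorem takes the form of the rigidity estimates known for eigenvalues of random matrices. Define the deterministic locations
$$
\gamma_{i,j}=\inf\{ y \in \Z : \E H(i,y) \ge j \} \in \Z \cup \{\pm\infty\}.
$$

\begin{cor}
\label{entries}
Let $\epsilon>0$ and $t=\lceil N^\epsilon \rceil$, and let $N$ be sufficiently large in terms of $\epsilon$. In the setting of Theorem~\ref{triangles}, the inequalities
$$
\gamma_{i,j-t} \le a_{i,j} \le \gamma_{i,j+t}
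$$
hold simultaneously for all entries with probability at least $1-e^{-N^\epsilon}$.
\end{cor}

{\it Proof.} By Theorem~\ref{triangles}, we have $|H-\E H|<t$ everywhere, except on an event of probability at most $2N^2\exp(-N^{2\epsilon-o(1)})$. Now use that $a_{i,j} \le y$ if and only if $H(i,y) \ge j$. \qed

\medskip

Theorem~\ref{main} compares the surface with its own mean. If the boundary values are close to a plane, of any slope, then we can also locate this mean.

\begin{cor}
\label{plane}
In the setting of Theorem~\ref{main}, let $\varphi:\R^2 \to \R$ be an affine function such that the boundary values satisfy $|b-\varphi| \le \Delta$ on $\partial\Lambda$. Then
$$
|\E h(x)-\varphi(x)| \le \Delta+C\sqrt{\Psi(V)\log V} \qquad \text{for all } x \in \Lambda,
$$
where $C$ depends only on $M$.
\end{cor}

{\it Proof.} Let $f=\E h$. By Theorem~\ref{main}, the event $[f]_r$ has probability at least $3/4$ for $r=C\sqrt{\Psi(V)\log V}$. Let $m$ be the maximum of $\psi=f-\varphi-\Delta$ on $\Lambda$, attained at $x_0$, and assume that $m>0$. The profile $\tilde f(x)=-f(2x_0-x)$ is the mean of a reflected and translated copy of our measure, which is a Gibbs measure in $2x_0-\Lambda$. Since $\varphi$ is affine, $f-\tilde f$ differs by a constant from
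$$
\psi(x)+\psi(2x_0-x).
$$
This function equals $2m$ at $x_0$. Let $U=\Lambda \cap (2x_0-\Lambda)$. If $x \in \partial U$, then $x$ and $2x_0-x$ both lie in $\Lambda \cup \partial\Lambda$, and one of them lies in $\partial\Lambda$. So the function is at most $m$ on $\partial U$, and Lemma~\ref{maximum}~(2) gives $m \le 5r$. This is the upper bound for $f-\varphi$. The lower bound follows by reflection. \qed

\end{document}
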